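\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\ue}{\underline{\eta}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Reduced multi-singularity loci]{Universal formulas for \\ reduced multi-singularity loci of maps}
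\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Thom--Kazarian principle computes the class of a multi-singularity locus only after multiplication by the order of a symmetry group. Ohmoto proved it with rational coefficients in characteristic zero, on the target for all proper maps and on the source for a restricted class of maps. We remove the symmetry factors and compute the classes of the loci themselves in integral Chow groups, torsion included. On the source we prove a formula of Herbert's type with integer coefficients. It holds for every multi-singularity type, in every codimension, over every field, and for every local complete intersection morphism of quasi-projective schemes which is proper on its critical locus. On the target we show that the reduced classes are not functions of the Landweber--Novikov classes. For proper maps of smooth varieties in characteristic zero, we prove that they are cobordism invariants and give a closed formula for them by a splitting principle.
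\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A tritangent plane of a surface has three points of contact, and none of them is the first. The same is true of the nodes of a curve in a linear system and of the sheets through a multiple point of a projection. The general formulas of enumerative geometry nevertheless count ordered tuples of points, and one divides by a factorial at the end. This does no harm when the answer is a number. It loses information when the answer lies in a group with torsion, and for real maps, whose loci are cycles modulo $2$, it can lose everything. This paper gives formulas which need no such division.

Let $f:X\to Y$ be a proper map of smooth varieties, of \emph{codimension} $\kappa=\dim Y-\dim X$. Its quotient Chern classes and Landweber--Novikov classes are
$$c_j(f)=c_j(f^*TY-TX),\qquad s_I(f)=f_*\big(c_1(f)^{i_1}c_2(f)^{i_2}\cdots\big).$$
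A multi-singularity type $\ue=(\eta_1,\dots,\eta_r)$ prescribes the singularities of $f$ at $r$ points of one fibre. For generic $f$, the closure of the set of first points is a locus $M_{\ue}\subset X$, with image $N_{\ue}\subset Y$. Put
$$m_{\ue}=\#\Aut(\eta_2,\dots,\eta_r)\,[M_{\ue}],\qquad n_{\ue}=\#\Aut(\eta_1,\dots,\eta_r)\,[N_{\ue}].$$
Kazarian \cite{Kaz03,Kaz06} predicted that there are \emph{residual polynomials} $R_{\ue}$ in the $c_j$ with
\begin{equation}\label{kaz}
m_{\ue}=\sum R_{J_1}\, f^*f_*(R_{J_2})\cdots f^*f_*(R_{J_s}),\qquad
n_{\ue}=\sum f_*(R_{J_1})\cdots f_*(R_{J_s}).
\end{equation}
The sums run over the partitions of $\{1,\dots,r\}$, the block containing $1$ is $J_1$, and $R_J$ belongs to the subtuple indexed by $J$. Ohmoto \cite{Oh} defined $m_{\ue}$ and $n_{\ue}$ for all proper maps. Over an algebraically closed field of characteristic zero, he proved the second formula in $\CH^*(Y)_\Q$. He proved the first in $\CH^*(X)_\Q$ for locally stable maps with $\kappa\ge0$ and quasi-homogeneous singularities, under a condition on the Euler classes of the strata \cite[Theorems 4.17, 4.18]{Oh}.

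Even with integer coefficients, \eqref{kaz} would not determine the \emph{reduced classes} $[M_{\ue}]$ and $[N_{\ue}]$. These are our subject. Fix types $\theta_1,\dots,\theta_\nu$. For $\alpha\in\N^\nu$, let $\bar n_\alpha$ be the reduced class of the fibres with $\alpha_j$ points of type $\theta_j$ for each $j$. Let $\bar m_{i,\alpha}$ be the reduced class of the points of type $\theta_i$ whose fibre contains $\alpha_j$ further points of type $\theta_j$ for each $j$. The precise statements are in \S\ref{thms}; here is an outline.

\begin{itemize}
\item[(i)] We define $\bar m_{i,\alpha}(f)$ and $\bar n_\alpha(f)$ over any field, for any local complete intersection (l.c.i.) morphism $f$ of quasi-projective schemes which is proper on its critical locus. For $\kappa\le 0$ this is weaker than properness. It is the hypothesis of the localized formulas expected by Kazarian, see \cite[\S7.1.5]{Oh}.

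\item[(ii)] For all these maps and all $\kappa\in\Z$ we prove
\begin{equation}\label{intro}
\bar m_{i,\alpha}(f)=\sum_{\beta+\gamma=\alpha}\bar R_{i,\beta}(f)\cdot f^*\bar n_\gamma(f),\qquad \bar R_{i,\beta}\in\Z[c_1,c_2,\dots].
\end{equation}
The identity is integral, and it holds with supports in the critical locus (Theorem \ref{source}). Table \ref{tab} shows some of the polynomials.

\item[(iii)] Multiplying \eqref{intro} by factorials gives both formulas \eqref{kaz}, integrally and in the same generality. It also shows that the residual polynomial of the type $\alpha$ is divisible by $\alpha_1!\cdots\alpha_\nu!/\gcd(\alpha_1,\dots,\alpha_\nu)$ (Corollary \ref{ordered}).

\item[(iv)] No formula in the $s_I(f)$ can give the reduced target classes: all $s_I(f)$ may vanish while $[N_{\ue}]\ne0$ (Example \ref{torsion}). In characteristic zero, for proper maps of smooth varieties, we prove that $\bar n_\alpha(f)$ depends only on the algebraic cobordism class of $f$, and we compute it from that class (Theorem \ref{target}).
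\end{itemize}

\begin{table}[ht]
$$
\begin{array}{c|l|l}
\hline
\beta & \kappa=1,\ \text{type }A_0 & \kappa=-1,\ \text{type }A_1\\
\hline
0 & 1 & c_1^2-c_2\\
1 & -c_1 & -7c_1^3+8c_1c_2-c_3\\
2 & c_1^2+c_2 & 69c_1^4-79c_1^2c_2+c_2^2+10c_1c_3-c_4\\
\hline
\end{array}
$$
\caption{The polynomials $\bar R_\beta$ for a single type. They are Kazarian's residual polynomials, as listed in \cite[\S4.6]{Oh}, divided by $\beta!$.}
\label{tab}
\end{table}

The proof of \eqref{intro} runs as follows. For a family with a marked point, divide the generating series of the classes $\bar m$ by that of the classes $\bar n$. The quotient is unchanged by deformations and by adding unmarked components. Using only these two moves, we replace the family by its linearization at the marked point. The quotient is therefore a characteristic class of the differential. Neither cobordism theory nor resolution of singularities is needed for this.

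Throughout, $k$ is a field, and Chow groups have integer coefficients. Schemes denoted by $Y$ are ordinary quasi-projective $k$-schemes. In \S2 and \S3 we collect the tools, and in \S4 we define the classes and state the theorems. Section 5 is needed only for the target formula. The proofs are in \S6, and \S7 says what is left open.

\section{Preliminaries}

\subsection{Motivational background}
For a self-transverse immersion with normal Euler class $e$, Herbert \cite{He} and Ronga \cite{Ro} proved that the multiple-point loci satisfy $[M_{r+1}]=f^*[N_r]-e\,[M_r]$. This is \eqref{intro} with $\bar R_\beta=(-e)^\beta$. Kleiman \cite{Kl} treated unordered multiple points of curvilinear maps by means of Hilbert schemes. For maps of higher corank, besides \cite{Oh}, there are the residue formulas for multiple points of B\'erczi and Szenes \cite{BS}. Koncki and Rim\'anyi \cite{KoR} derive a structure theorem for Segre--Schwartz--MacPherson classes of multi-singularity loci from a conjectural Thom principle.

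Several ideas below come from earlier work. The definition of the classes by geometric subsets of Hilbert schemes, and the plan of viewing target classes as cobordism operations, are Ohmoto's. Double-point degenerations were applied to generating series of Hilbert schemes by Levine--Pandharipande \cite{LP} and Tzeng \cite{Tz}; see Rennemo \cite{Re} for another approach to universality. Quasi-smooth derived schemes serve as cobordism cycles in \cite{LS,An,EHKSY}. Vishik constructed cobordism operations from unordered pairs of points \cite{V1}, and proved that all operations on algebraic cobordism are determined on products of projective spaces \cite{V2}.

\subsection{A digest of quasi-smooth morphisms}
Even for a generic map $f$ we need the projection $X\times_YX\to X$, which is in general not l.c.i. We therefore use derived schemes; see \cite{KhR}, \cite[\S2]{An}. Except in \S5, fibre products and zero loci $Z(g)$ are derived. Properness, quasi-projectivity and Chow groups refer to the underlying ordinary scheme.

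A morphism $X\to Y$ is \emph{quasi-smooth of codimension $\kappa$} if $X$ is locally the zero locus of $m+\kappa$ functions on an open subset of some $\bA^m_Y$. For ordinary schemes this means l.c.i. The notion is stable under composition and base change, and a $Y$-morphism from a quasi-smooth $Y$-scheme to a smooth one is quasi-smooth.

The tangent complex $\bT_{X/Y}$ is locally a complex of vector bundles in degrees $0$ and $1$. The support of its $H^1$ is the \emph{critical locus} $C(X/Y)$, the set where the morphism is not smooth. It commutes with base change, and it is all of $X$ if $\kappa>0$. A \emph{presentation} of such a complex is a bundle map $\phi:T\to E$ quasi-isomorphic to it. The tangent complex of an l.c.i. morphism $f$ of quasi-projective schemes has a presentation; for smooth varieties one can take $df$.

\begin{lem}\label{chart}
Let $Y$ be affine, let $X$ be quasi-projective and quasi-smooth over $Y$, and let $\sigma:Y\to X$ be a section.
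\begin{enumerate}
\item There are vector bundles $T,E$ on $Y$, an open neighbourhood $W\subset T$ of the zero section, and a section $g$ of $E$ on $W$, such that a neighbourhood of $\sigma(Y)$ is isomorphic to $Z(g)$ and $\sigma$ corresponds to the zero section. The linear part $\phi:T\to E$ of $g$ is a presentation of $\sigma^*\bT_{X/Y}$.
\item For any two presentations $\phi,\phi'$ there are bundles $K,K'$ with $\phi\oplus id_K\simeq\phi'\oplus id_{K'}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Embed the underlying scheme of $X$ in $\bP^N_Y$. Then $\sigma$ is a line subbundle of $\cO^{N+1}$, and a complement of it gives a hyperplane missing $\sigma(Y)$. On the affine complement of this hyperplane, invert a function which is $1$ on $\sigma(Y)$ and $0$ on $\overline X-X$. This gives an affine neighbourhood $U\subset X$ of $\sigma(Y)$.

Choose a closed embedding $U\to T=\bA^m_Y$ taking $\sigma$ to the zero section. It is quasi-smooth. Let $E^\vee$ be the restriction of its conormal bundle to $\sigma(Y)$. Being projective, $E^\vee$ lifts to the homotopy fibre of $\cO(T)\to\cO(U)$. The lift gives $g$ and a closed embedding $U\to Z(g)$ whose cotangent complex vanishes along $\sigma(Y)$. This embedding is an isomorphism near $\sigma(Y)$; compare \cite[Proposition 2.3.8]{KhR}.

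(2) As $Y$ is affine, there is a chain map $\phi\to\phi'$ which is a quasi-isomorphism. Adding $id_{T'}$ to $\phi$, where $T'$ is the source of $\phi'$, makes it surjective in both degrees. Its kernel is acyclic, so it has the form $id_{K'}$. A degreewise split extension with contractible kernel splits.
\end{proof}

\subsection{A digest of Intersection Theory}
For a closed subset $C\subset Y$, let $\CH^*(C\to Y)$ be the bivariant group of \cite[Chapter 17]{Fu}. Its elements are compatible operators $\CH_*(Y')\to\CH_*(C\times_YY')$, given for all $Y'\to Y$. Put $\CH^*(Y)=\CH^*(Y\to Y)$. For smooth $Y$, these groups are $\CH_{\dim Y-*}(C)$ and the usual Chow ring. Our stacks are quotients by products of general linear groups, and their Chow groups are those of \cite{EG}. We use two standard facts.

\begin{itemize}
\item[(I1)] Over every $Y$ there is a torsor under a vector bundle whose total space is affine \cite{Jo}. We call it a \emph{Jouanolou torsor}. Pull-back along a torsor under a vector bundle is bijective on Chow groups, hence injective on bivariant groups.
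\item[(I2)] A representable quasi-smooth morphism $h$ has a virtual pull-back $h^!$, which acts after every base change. It is compatible with base change and composition. It commutes with proper push-forward, flat pull-back and other virtual pull-backs. It is the flat pull-back if $h$ is smooth, and the refined Gysin map if $h$ is a regular embedding. See \cite[\S\S3--4]{Ma}, and \cite{Kh} for the derived formulation.
\end{itemize}

Let $f:X\to Y$ be l.c.i. and proper on $C(f)=C(X/Y)$. We define
$$f_*:\CH^j(C(f)\to X)\to\CH^{j+\kappa}(Y),\qquad (f_*c)\cap\omega=(f|_{C(f)})_*(c\cap f^!\omega).$$
It satisfies $f_*(c\cdot f^*c')=f_*(c)\cdot c'$.

\subsection{Polynomials supported on the critical locus}
Fix $\kappa$. The group $G=GL_m\times GL_{m+\kappa}$ acts on $\Hom_m=\Hom(k^m,k^{m+\kappa})$. The ring $\CH_G^*(\Hom_m)$ is the polynomial ring in the Chern classes of the two tautological bundles $T,E$. Let $\Sigma\subset\Hom_m$ consist of the maps which are not surjective. The next lemma uses the familiar Euler class argument, as in \cite{FR}.

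\begin{lem}\label{inj}
The map $\CH^G_*(\Sigma)\to\CH^G_*(\Hom_m)$ is injective.
\end{lem}

\begin{proof}
We may assume $\kappa\le0$. Let $\Sigma_j$ be the orbit of maps with cokernel of dimension $j$. Its stabilizer is an extension of a product of general linear groups by a split unipotent group. So $\CH^*_G(\Sigma_j)$ is a polynomial ring over $\Z$, and the top Chern class of the normal bundle $\Hom(\ker,\operatorname{coker})$ is a nonzero element of it. Suppose a class on $\overline\Sigma_j$ vanishes on $\Hom_m$. By the self-intersection formula it vanishes on $\Sigma_j$, so it comes from $\overline\Sigma_{j+1}$. Start with $j=1$ and repeat.
\end{proof}

Following Pragacz's notion of a polynomial supported on a degeneracy locus \cite{Pr}, call $R\in\Z[c_1,c_2,\dots]$ \emph{critical} if $R(c(E-T))$ comes from $\CH^G_*(\Sigma)$ for every $m$. For $\kappa>0$ every polynomial is critical. By Lemma \ref{inj} the lift to $\Sigma$ is unique, and it is a bivariant class because $\Hom_m$ is smooth. Let $\phi:T\to E$ be a bundle map on $Y$ with $\operatorname{rk}E-\operatorname{rk}T=\kappa$, and let $C(\phi)$ be the set where it is not surjective. Pulling back the lift gives
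$$R(\phi)\in\CH^*(C(\phi)\to Y),$$
whose image in $\CH^*(Y)$ is $R(c(E-T))$.

\begin{lem}\label{detect}
Let $R$ be a homogeneous critical polynomial. If $f_*R(c(f))=0$ for every map $f$ of codimension $\kappa$ between smooth projective varieties, then $R=0$.
\end{lem}

\begin{proof}
Let $d$ be the degree of $R$. If $d+\kappa<0$, then $d$ is smaller than $\operatorname{codim}\Sigma=1-\kappa$, so $R=0$. Otherwise take a constant map $V\to\bP^{d+\kappa}$, where $V$ is a product of projective spaces of total dimension $d$. We get $\int_VR(c(-TV))=0$. The matrix of Chern numbers of these $V$ is nonsingular \cite[\S16]{MS}, so $R=0$.
\end{proof}

\section{Hilbert schemes}

\subsection{Families}
From now on $\kappa\in\Z$ is fixed.

\begin{definition}
A \emph{family} over $Y$ is a quasi-smooth morphism $X\to Y$ of codimension $\kappa$, with $X$ quasi-projective and $C(X/Y)$ proper over $Y$. A \emph{pointed family} also has a section $\sigma$, and we put $C_\sigma=\sigma^{-1}C(X/Y)$.

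A \emph{homotopy} is a family over $Y\times\bA^1$; it joins its fibres over $0$ and $1$. In a homotopy of pointed families we require $C_\sigma$ to have the form $C\times\bA^1$. We write $\sim$ for the equivalence relation generated by homotopies.
\end{definition}

\subsection{Relative Hilbert schemes}
Let $\cA_n$ be the stack of finite flat schemes of length $n$. It is the quotient by $GL_n$ of the affine scheme of commutative algebra structures on $k^n$ \cite{Po}. Let $\cA_{n,r}$ be the $r$-th fibre power of the universal scheme. It classifies finite schemes with $r$ marked points, which may coincide, and it is finite over $\cA_n$.

For a family $X/Y$, consider the derived space, over $\cA_n\times Y$, of $Y$-maps from the universal scheme to $X$. Let $H_n=H_n(X/Y)$ be its open part consisting of closed embeddings. The underlying scheme of $H_n$ is the usual relative Hilbert scheme of $n$ points. There are morphisms
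$$h:H_n\to\cA_n\times Y,\qquad h_\bullet:H_n\times_{\cA_n}\cA_{n,1}\to\cA_{n,1}\times X,$$
where $h_\bullet$ records the image of the marked point.

\begin{lem}\label{qs}
The morphisms $h$ and $h_\bullet$ are quasi-smooth, of codimensions $\kappa n$ and $\kappa(n-1)$. If $X/Y$ is smooth, so is $h$.
\end{lem}

\begin{proof}
A finite subset of a fibre lies in an open set $Z(g_1,\dots,g_l)\subset W$, with $W$ open in $\bA^m_Y$ and $l=m+\kappa$. Let $\mathcal Q$ be the universal bundle of algebras, of rank $n$. The embeddings into $W$ form an open subset of the vector bundle $\mathcal Q^{m}$. Those into $X$ form the zero locus of the section of $\mathcal Q^{l}$ given by $g$. This proves the claims about $h$.

A marked point splits $\mathcal Q=\cO\oplus\mathcal I$. The $\cO$-components are a point of $W$ and the equations of $X$ at that point. What remains is the zero locus of a section of $\mathcal I^{l}$ on an open subset of the bundle $\mathcal I^m$ over $\cA_{n,1}\times X$.
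\end{proof}

For a pointed family, let $h_\sigma:H_{n,\sigma}\to\cA_{n,1}\times Y$ be the base change of $h_\bullet$ along $\sigma$. Its source parametrizes the subschemes which contain the marked point.

\section{Thom--Kazarian Principle}

\subsection{Geometric cycles}
A \emph{type} $\eta$ is a geometrically integral, locally closed substack of some $\cA_{n,1}$ whose geometric points are connected schemes of embedding dimension $>-\kappa$. Put $n(\eta)=n$ and $\ell(\eta)=\kappa n-\dim\eta$.

The basic example is the orbit of one local algebra with residue field $k$. For a finitely determined germ $g$ with determinacy degree $d$, one takes the algebra $\cO/((g)+\mathfrak m^{d+1})$, as in \cite{Oh}. The condition on the embedding dimension then says that $g$ is not a submersion. Families of such orbits are allowed as well.

Fix types $\theta_1,\dots,\theta_\nu$, and let $e_1,\dots,e_\nu$ be the standard basis of $\N^\nu$. Write
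$$\alpha!=\prod\alpha_j!,\qquad t^\alpha=\prod t_j^{\alpha_j},\qquad n(\alpha)=\sum\alpha_jn(\theta_j),\qquad \ell(\alpha)=\sum\alpha_j\ell(\theta_j).$$
Let $\ue=(\eta_1,\dots,\eta_r)$ have \emph{content} $\alpha$, meaning that $\theta_j$ is listed $\alpha_j$ times. Define $\Xi(\ue)\subset\cA_{n(\alpha),r}$ as the reduced closure of the image of $\eta_1\times\dots\times\eta_r$ under disjoint union. It is geometrically integral.

At every point $(Z;p_1,\dots,p_r)$ of $\Xi(\ue)$, the following holds:
\begin{itemize}
\item[$(*)$] $Z$ is supported at the $p_j$, and has embedding dimension $>-\kappa$ at each of them.
\end{itemize}
Indeed, both conditions are closed: the first because the universal scheme is flat, the second by semicontinuity.

Permutations of marked points of the same type act on $\Xi(\ue)$, freely where the points are distinct. Hence the push-forward of $[\Xi(\ue)]$ to $\cA_{n(\alpha)}$ is divisible by $\alpha!$ as a cycle. Call the quotient $\zeta_\alpha$. In the same way, push $[\Xi(\theta_i,\eta_1,\dots,\eta_r)]$ forward to $\cA_{n(\alpha+e_i),1}$, keeping the first point, and divide by $\alpha!$. Call the resulting cycle $\zeta_{i,\alpha}$. Forgetting the point sends $\zeta_{i,\alpha}$ to $(\alpha_i+1)\zeta_{\alpha+e_i}$.

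Disjoint union defines maps
$$\mu:\coprod_{a+b=n}\cA_a\times\cA_b\to\cA_n,\qquad \mu:\coprod_{a+b=n}\cA_{a,1}\times\cA_b\to\cA_{n,1}.$$
They are \'etale, because idempotents lift uniquely.

\begin{lem}\label{cycles}
As cycles, $\mu^*\zeta_\alpha=\sum_{\beta+\gamma=\alpha}\zeta_\beta\times\zeta_\gamma$ and $\mu^*\zeta_{i,\alpha}=\sum_{\beta+\gamma=\alpha}\zeta_{i,\beta}\times\zeta_\gamma$.
\end{lem}

\begin{proof}
\'Etale base change commutes with reduced closure. So the base change of $\Xi(\ue)$ is the disjoint union of the $\Xi(\ue_I)\times\Xi(\ue_J)$ over all $I\sqcup J=\{1,\dots,r\}$. There are $\alpha!/(\beta!\gamma!)$ subsets $I$ of content $\beta$. Push forward and divide by $\alpha!$, which is allowed because groups of cycles are free. In the pointed case the first point lies in the first summand, and the count is the same.
\end{proof}

\subsection{Reduced multi-singularity loci classes}
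Let $X/Y$ be a family. At a smooth point, a fibre has embedding dimension $-\kappa$. By $(*)$, a point of $H_n$ over the support of $\zeta_\alpha$ is therefore a subscheme supported in $C(X/Y)$. These points form a closed subset of the relative Hilbert scheme of an infinitesimal neighbourhood of $C(X/Y)$. So the projection $q$ from this subset to $Y$ is proper. Likewise, the part of $H_{n,\sigma}$ over the support of $\zeta_{i,\alpha}$ is proper over $C_\sigma$.

\begin{definition}\label{classes}
For $Y'\to Y$ and $\omega\in\CH_*(Y')$, put
$$\bar n_\alpha(X)\cap\omega=q_*h^!(\zeta_\alpha\times\omega),\qquad
\bar m_{i,\alpha}(X,\sigma)\cap\omega=q_*h_\sigma^!(\zeta_{i,\alpha}\times\omega).$$
By (I2) these are classes in $\CH^{\ell(\alpha)}(Y)$ and $\CH^{\ell(\alpha+e_i)-\kappa}(C_\sigma\to Y)$. Their generating series are $\bar n=\sum\bar n_\alpha t^\alpha$ and $\bar m_i=\sum\bar m_{i,\alpha}t^\alpha$. Since $\bar n_0=1$, the series $\bar n$ is invertible.

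If $f:X\to Y$ is a family and $X$ is an ordinary scheme, we put $\bar n(f)=\bar n(X)$ and
$$\bar m_i(f)=\bar m_i(X\times_YX\to X,\ \Delta)\in\CH^*(C(f)\to X)[[t]],$$
where $\Delta$ is the diagonal section.
\end{definition}

For $\ue$ of content $\alpha$ with $\eta_1=\theta_i$, the ordered classes are
\begin{equation}\label{factor}
n_{\ue}(f)=\alpha!\,\bar n_\alpha(f),\qquad m_{\ue}(f)=(\alpha-e_i)!\,\bar m_{i,\alpha-e_i}(f).
\end{equation}

\begin{rem}[Comparison with the loci]
Suppose $k$ is algebraically closed of characteristic zero, $f$ is a proper map of smooth varieties, and the $\theta_j$ are distinct types of finitely determined germs. The graph of $f$ factors $h$ as
$$H_n\to X^{[n]}\times Y\to\cA_n\times Y.$$
The second map is smooth, and it pulls $\Xi(\ue)$ back to Ohmoto's geometric subset. The first is the base change of his Hilbert extension map $X^{[n]}\to(X\times Y)^{[n]}$. By (I2), the classes \eqref{factor} are those of \cite[Definition 4.9]{Oh}.

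If $f$ is locally stable, then $H^0(Z,TX)\oplus T_yY\to H^0(Z,f^*TY)$ is surjective for every finite $Z\subset f^{-1}(y)$. So $H_n\to\cA_n$ is smooth, and our classes are push-forwards of flat pull-backs of cycles. The degree count in \cite[Proposition 4.15]{Oh} is then an equality of cycles, which can be divided by the factorials. It gives
$$\bar n_\alpha(f)=[N_{\ue}],\qquad \bar m_{i,\alpha-e_i}(f)=[M_{\ue}].$$
\end{rem}

\begin{prop}\label{formal}
\begin{enumerate}
\item The series $\bar n$ and $\bar m_i$ commute with base change and are invariant under $\sim$.
\item If $X_1,X_2$ are families and $\sigma$ is a section of $X_1$, then
$$\bar n(X_1\sqcup X_2)=\bar n(X_1)\,\bar n(X_2),\qquad \bar m_i(X_1\sqcup X_2,\sigma)=\bar m_i(X_1,\sigma)\,\bar n(X_2).$$
The first identity does not need the section.
\item $f_*\bar m_{i,\alpha}(f)=(\alpha_i+1)\,\bar n_{\alpha+e_i}(f)$.
\end{enumerate}
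\end{prop}

\begin{proof}
(1) The formation of $h$ and $h_\sigma$ commutes with base change. Let $c$ be a class over $Y\times\bA^1$ with support $C\times\bA^1$. Its restriction to $Y\times\{s\}$ sends $\omega$ to $i_s^!(c\cap(\omega\times\bA^1))$. Both $i_0^!$ and $i_1^!$ are inverse to flat pull-back, so the two restrictions agree.

(2) We have $H_n(X_1\sqcup X_2)=\coprod H_a(X_1)\times_YH_b(X_2)$. On each piece, $h$ is $h_1\times_Yh_2$ followed by $\mu$. By (I2) and Lemma \ref{cycles},
$$h^!(\zeta_\alpha\times\omega)=\sum_{\beta+\gamma=\alpha}h_1^!\big(\zeta_\beta\times h_2^!(\zeta_\gamma\times\omega)\big).$$
Push forward along the second factor, which commutes with $h_1^!$, and then along the first. For the pointed identity replace $H_a(X_1)$ by $H_{a,\sigma}(X_1)$.

(3) For the diagonal section, $h_\Delta=h_\bullet$. The composite $(id\times f)\circ h_\bullet$ is the base change of $h$ to $\cA_{n,1}$. Hence $h_\bullet^!(\zeta_{i,\alpha}\times f^!\omega)=h^!(\zeta_{i,\alpha}\times\omega)$. Now forget the marked point and push forward to $Y'$.
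\end{proof}

\subsection{Main Theorems}\label{thms}

\begin{thm}[Reduced source classes]\label{source}
Let $k$ be any field, let $\kappa\in\Z$, and let $\theta_1,\dots,\theta_\nu$ be types. There are unique critical polynomials $\bar R_{i,\alpha}\in\Z[c_1,c_2,\dots]$, homogeneous of degree $\ell(\alpha+e_i)-\kappa$, with the following property. Let $f:X\to Y$ be an l.c.i. morphism of codimension $\kappa$ between quasi-projective schemes, proper on $C(f)$. Then
\begin{align}
\bar m_{i,\alpha}(f)&=\sum_{\beta+\gamma=\alpha}\bar R_{i,\beta}(f)\cdot f^*\bar n_\gamma(f)&&\text{in }\CH^*(C(f)\to X),\label{herbert}\\
(\alpha_i+1)\,\bar n_{\alpha+e_i}(f)&=\sum_{\beta+\gamma=\alpha}f_*\big(\bar R_{i,\beta}(f)\big)\cdot\bar n_\gamma(f)&&\text{in }\CH^*(Y).\label{newton}
\end{align}
Here $\bar R_{i,\beta}(f)=\bar R_{i,\beta}(\phi)$ for any presentation $\phi$ of $\bT_{X/Y}$.
\end{thm}

\begin{cor}[Ordered classes]\label{ordered}
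For $\alpha\ne0$, the polynomial $R_\alpha=(\alpha-e_i)!\,\bar R_{i,\alpha-e_i}$ is the same for all $i$ with $\alpha_i>0$. It is divisible by $\alpha!/\gcd(\alpha_1,\dots,\alpha_\nu)$ in $\Z[c_1,c_2,\dots]$. With these residual polynomials, both formulas \eqref{kaz} hold integrally for every $f$ as in Theorem \ref{source}.
\end{cor}

Formula \eqref{newton} has the shape of Newton's identities, with the $\bar n_\alpha$ in the role of Chern classes and the $s_I$ in the role of power sums. As with Chern classes, one gets past the factor on the left by a splitting principle.

Let $\operatorname{char}k=0$. Let $\Omega^*$ be algebraic cobordism and $\bL=\Omega^*(k)$; see \S5. The degree $\kappa$ part of $\bL[\xi_1,\dots,\xi_p]$ is spanned by the monomials $[V]\xi^d$, with $V$ smooth projective and $|d|-\dim V=\kappa$. For a polynomial $R$ in Chern classes, put
$$s_R([V]\xi^d)=x^d\int_VR\Big(c(TV)^{-1}\prod_j(1+x_j)^{d_j}\Big)\ \in\Z[x_1,\dots,x_p].$$
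This depends only on the Chern numbers of $V$, so it extends additively to all $F\in\bL[\xi]$ of degree $\kappa$. Define
$$\Phi_F(x_1,\dots,x_p)=\exp\Big(\sum_{\alpha\ne0}s_{R_\alpha}(F)\,\frac{t^\alpha}{\alpha!}\Big).$$
A \emph{modification} is a projective birational morphism from a smooth variety.

\begin{thm}[Reduced target classes]\label{target}
Let $\operatorname{char}k=0$. Then every $\Phi_F$ lies in $\Z[x_1,\dots,x_p][[t]]$. Let $f:X\to Y$ be a proper map of codimension $\kappa$ between smooth quasi-projective varieties, with $Y$ connected.
\begin{enumerate}
\item The series $\bar n(f)$ depends only on $[f]\in\Omega^\kappa(Y)$.
\item There are a modification $\pi:Y'\to Y$, line bundles $L_1,\dots,L_p$ on $Y'$, and $F\in\bL[\xi_1,\dots,\xi_p]$ of degree $\kappa$, such that $\pi^*[f]=F(c_1^\Omega(L_1),\dots,c_1^\Omega(L_p))$.
\item For every such choice,
$$\sum_\alpha\bar n_\alpha(f)\,t^\alpha=\pi_*\,\Phi_F\big(c_1(L_1),\dots,c_1(L_p)\big)\qquad\text{in }\CH^*(Y)[[t]].$$
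\end{enumerate}
\end{thm}

Thus the factorials are cancelled in a polynomial ring, before any Chow class is substituted. For these maps, Theorems \ref{source} and \ref{target} together determine all the reduced classes.

\subsection{Examples}

\begin{exam}[Torsion]\label{torsion}
Let $\kappa\ge1$, $r\ge2$ and $N\ge r\kappa$. Let $Y$ be the complement of the zero section in the line bundle $\cO(r)$ over $\bP^N$, so that
$$\CH^*(Y)=\Z[x]/(rx,x^{N+1}).$$
Take $r$ coordinate subspaces of codimension $\kappa$, defined by disjoint sets of coordinates. Let $X$ be the disjoint union of their preimages. Then $f:X\to Y$ is a proper self-transverse immersion.

Each $s_I(f)$ is $r$ times a class of positive degree, so it vanishes. For the type $A_0$, that is, a reduced point, Proposition \ref{formal}(2) gives $\bar n(f)=(1+x^\kappa t)^r$. The $r$-fold locus therefore has class $x^{r\kappa}\ne0$. The empty map has the same Landweber--Novikov classes and no multiple points. So the cobordism class in Theorem \ref{target} cannot be replaced by the $s_I(f)$.
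\end{exam}

\begin{exam}[Real maps]
For a smooth variety over $\R$, the cycle map $\CH^*(X)\to H^*(X(\R);\Z/2)$ of Borel and Haefliger \cite{BH} is a ring homomorphism. It commutes with pull-backs and takes $c_j$ to $w_j$. It kills $m_{\ue}$ as soon as a type is repeated among $\eta_2,\dots,\eta_r$, so \eqref{kaz} says nothing about such a locus. In contrast, \eqref{herbert} gives a formula for every type. For the multiple points of a proper locally stable real algebraic map with $\kappa=1$, it reads
$$[M_3(\R)]=f^*[N_2(\R)]+w_1(f)\,f^*[N_1(\R)]+w_1(f)^2+w_2(f).$$
Here $M_3(\R)$ consists of all real points of the triple-point locus, including those whose two companions are complex conjugate. The same convention applies to $N_2(\R)$.
\end{exam}

\section{Algebraic Cobordism}

In this section $\operatorname{char}k=0$, and $Y$ is smooth and connected.

\subsection{Basic facts}
We use the following results.
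\begin{itemize}
\item[($\Omega$1)] \cite[Theorem 1]{LP} The group $\Omega^\kappa(Y)$ is generated by the projective maps of codimension $\kappa$ from smooth varieties to $Y$. Disjoint union is the sum, and the relations are
$$[M_1]+[\bP_D(N_{D/A}\oplus\cO)]=[A]+[B].$$
Here $M$ is smooth and projective over $Y\times\bP^1$. Its fibre $M_1$ over $1$ is smooth, and its fibre over $0$ is the sum of two smooth divisors $A,B$ meeting transversely in $D$.
\item[($\Omega$2)] \cite[Proposition 3.3.1]{LM} For a smooth closed $Z\subset Y$, the group $\Omega^*(Y)$ is generated by maps transverse to $Z$. Pull-backs in $\Omega^*$ are given by fibre product in the transverse case.
\item[($\Omega$3)] \cite[Theorem 4.5.1]{LM} The natural map $\Omega^*(Y)\to\CH^*(Y)$ is surjective, with kernel $\bL^{<0}\cdot\Omega^*(Y)$.
\end{itemize}

\subsection{A splitting principle}
With rational coefficients, the next lemma is due to Molcho, Pandharipande and Schmitt \cite{MPS}. We give a proof over $\Z$.

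\begin{lem}\label{splitCH}
Every class in $\CH^*(Y)$ becomes an integer polynomial in divisor classes on some modification of $Y$.
\end{lem}

\begin{proof}
Call such a class \emph{split}. Two modifications are dominated by a third, so the split classes form a subring. A class is split if its pull-back to some modification is split. We use induction on $\dim Y$, and Hironaka's theorems \cite{Hi}.

A class of positive degree is supported on a proper closed subset. On a suitable modification, the preimage of this subset is a divisor with smooth components, and the class is a sum of push-forwards from them. It is therefore enough to prove the following.

\smallskip
\emph{Let $j:D\to Y$ be a smooth connected divisor, $g:D\to Z$ a map to a smooth quasi-projective variety, and $\gamma\in\CH^*(Z)$. Then $j_*g^*\gamma$ is split.}
\smallskip

We use a second induction, on the dimension of $Z_1=\overline{g(D)}$. Let $Z_0\subset Z_1$ be a nowhere dense closed subscheme. Blow up $Y$ along $g^{-1}(Z_0)\subset D$ and resolve, changing nothing outside $g^{-1}(Z_0)$. This gives a modification $\pi:Y'\to Y$ on which $\pi^*D=D'+\sum m_aD_a$ has smooth components, $D'$ being the strict transform. Then
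$$\pi^*j_*g^*\gamma=j'_*(\gamma|_{D'})+\sum m_a\,j_{a*}(\gamma|_{D_a}),$$
where $j',j_a$ are the inclusions. Each $D_a$ maps into $Z_0$, so the last sum is split by the second induction. We may thus replace $(Y,D)$ by $(Y',D')$. The preimage of $g^{-1}(Z_0)$ in $Y'$ is a Cartier divisor, and it restricts on $D'$ to the preimage of $Z_0$. So the replacement achieves two things:
\begin{itemize}
\item[(a)] $D$ maps to the blow-up of $Z_1$ along $Z_0$;
\item[(b)] if $Z_0$ is a Cartier divisor, its pull-back to $D$ is the restriction of a divisor class on $Y$.
\end{itemize}

Since $\dim Z_1<\dim Y$, the first induction gives a modification of $Z_1$ on which $\gamma$ is a polynomial in classes of effective divisors. A projective birational morphism of quasi-projective varieties is a blow-up. By (a), we may therefore assume that $Z$ is this modification and that $g$ is dominant. Applying (b) to each divisor in turn, we may assume $g^*\gamma=j^*\delta$, where $\delta$ is a polynomial in divisor classes. Then $j_*g^*\gamma=[D]\,\delta$ is split.
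\end{proof}

\begin{cor}\label{splitO}
Every $y\in\Omega^d(Y)$ becomes, on some modification, a homogeneous polynomial over $\bL$ in first Chern classes of line bundles.
\end{cor}

\begin{proof}
Use descending induction on $d$, for all $Y$ of a given dimension. If $d>\dim Y$, then $y=0$. In general, Lemma \ref{splitCH} and ($\Omega$3) show that on some modification $y$ is such a polynomial plus a finite sum $\sum\lambda_ay_a$ with $\lambda_a\in\bL^{<0}$. The $y_a$ have degree $>d$, so the induction applies to them.
\end{proof}

\section{Proof of Theorems}

The field $k$ is arbitrary until \S\ref{prooftarget}.

\subsection{Double-point degeneration}
We show that the double-point relation is a chain of homotopies, once singular total spaces are allowed. The construction is made first for the node $ab=0$ in the plane.

Let $\Gm$ act so that the coordinates $a,u$ have weight $1$, the coordinates $b,v$ have weight $-1$, and $s,z$ have weight $0$. Let $\bA^1_a$ and $\bA^1_b$ be the axes of the plane $\bA^2$ with coordinates $(a,b)$. Map the projective lines $\bP^1_u$ and $\bP^1_v$ to its origin. The symbol $\vee$ denotes two of these curves glued transversely at the points with coordinate $0$. Thus $N=\bA^1_a\vee\bA^1_b$ is the node.

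A \emph{move} is an l.c.i. surface $\Gamma$ with a $\Gm$-action and an equivariantly projective morphism $\Gamma\to N\times\bA^1_s$, which is an isomorphism over $(N-0)\times\bA^1_s$ and makes $\Gamma$ flat over $\bA^1_s$. It joins the curves $\Gamma_0$ and $\Gamma_1$.

\begin{lem}\label{moves}
The curves $N\sqcup\bP^1_u$ and $\bA^1_a\sqcup\bA^1_b$ are joined by a chain of four moves.
\end{lem}

\begin{proof}
The closure of $\{uv=s\}$ in $\bP^1_u\times\bP^1_v\times\bA^1_s$ joins $\bP^1_u$ to $\bP^1_u\vee\bP^1_v$. Its disjoint union with $N\times\bA^1_s$ is the first move. In the same way, the closure of $\{av=s\}$ joins $\bA^1_a\vee\bP^1_v$ to $\bA^1_a$, and that of $\{ub=s\}$ joins $\bP^1_u\vee\bA^1_b$ to $\bA^1_b$. Their disjoint union is the last move. It remains to join the two curves
\begin{equation}\label{swap}
(\bA^1_a\vee\bA^1_b)\sqcup(\bP^1_u\vee\bP^1_v)\qquad\text{and}\qquad(\bA^1_a\vee\bP^1_v)\sqcup(\bP^1_u\vee\bA^1_b).
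\end{equation}
We do this by letting the two nodes of each curve collide.

Let $(w,w')$ be either $(z,z-s)$ or $(z-s,z)$. In $\bA^2\times\bA^1_s\times\bA^1_z\times\bP^1_u\times\bP^1_v$, let $S$ be the union of the closures of
$$\{b=v=0,\ a=zu\}\qquad\text{and}\qquad\{a=u=0,\ b=wv\}.$$
It is covered by three charts. Define a divisor $\Gamma\subset S$ by the last column of the following table.
$$
\begin{array}{l|l|l}
\text{chart}&\text{coordinate ring of }S&\text{equation of }\Gamma\\ \hline
u,v\ne\infty& k[s,z,u,v]/(uv)& z(z-s)\\
u\ne0& k[s,a,u^{-1}],\quad z=au^{-1}& a(z-s)\\
v\ne0& k[s,b,v^{-1}],\quad w=bv^{-1}& bw'
\end{array}
$$
On the overlaps, the second and third equations are the first one multiplied by the units $u$ and $v$. So $\Gamma$ is well defined and invariant. For every value of $s$ the equations are non-zero-divisors, so $\Gamma$ is l.c.i. and flat over $\bA^1_s$.

We have $ab=0$ and $z(z-s)=0$ on all of $\Gamma$. Hence $\Gamma$ is finite over $N\times\bA^1_s\times\bP^1_u\times\bP^1_v$, and so equivariantly projective over $N\times\bA^1_s$. Where $a\ne0$ it is the graph $u^{-1}=s/a$, and where $b\ne0$ it is the graph $v^{-1}=\pm s/b$. Thus $\Gamma$ is a move.

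For $s=1$, the first component of $S$ contributes $\bP^1_u$ at $z=0$ and $\bA^1_a$ at $z=1$. The second contributes $\bP^1_v$ at $w=0$ and $\bA^1_b$ at $w'=0$. The two choices of $(w,w')$ therefore give the two curves \eqref{swap}. For $s=0$ both choices give the same curve.
\end{proof}

\begin{prop}\label{dpr}
Let $M$ be quasi-projective and quasi-smooth of codimension $\kappa-1$ over $Y$. Let $L$ be a line bundle on $M$, and let $a$ and $b$ be sections of $L$ and $L^{-1}$. Put
$$M_0=Z(ab),\quad A=Z(b),\quad B=Z(a),\quad D=Z(a,b),\quad P=\bP_D(L\oplus\cO).$$
If $M_0$ is a family, then so are $A,B,P$, and
$$M_0\sqcup P\ \sim\ A\sqcup B.$$
If $\sigma$ is a section of $B-D$, this is an equivalence of families pointed by $\sigma$.
\end{prop}

\begin{proof}
The data $(L,a,b)$ define a map $M\to[\bA^2/\Gm]$. For a move $\Gamma$ put
$$M_\Gamma=M\times_{[\bA^2/\Gm]}[\Gamma/\Gm].$$
Since $\Gamma$ is an l.c.i. surface, the morphism $\Gamma\to\bA^2\times\bA^1_s$ is l.c.i. of codimension $1$. So $M_\Gamma\to M\times\bA^1$ is quasi-smooth of codimension $1$, and $M_\Gamma\to Y\times\bA^1$ is quasi-smooth of codimension $\kappa$.

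The morphism $M_\Gamma\to M_0\times\bA^1$ is projective, and it is an isomorphism outside $D\times\bA^1$. We have $D\subset C(M_0/Y)$, because $d(ab)$ vanishes at the points of $D$. The critical locus of $M_\Gamma$ is therefore a closed subset of the preimage of $C(M_0/Y)\times\bA^1$, and so it is proper over $Y\times\bA^1$. Thus $M_\Gamma$ is a homotopy. Near $\sigma(Y)\times\bA^1$ it is a product, so it is also a homotopy of pointed families.

By flatness, its fibres are obtained from $\Gamma_0$ and $\Gamma_1$ by the same fibre product. The curves $N$, $\bA^1_a$, $\bA^1_b$ and $\bP^1_u$ give $M_0$, $A$, $B$ and $P$. Now apply Lemma \ref{moves}.
\end{proof}

\subsection{Linearization at the marked point}
For a pointed family put
$$\rho_i(X,\sigma)=\bar m_i(X,\sigma)\cdot\bar n(X)^{-1}\ \in\CH^*(C_\sigma\to Y)[[t]].$$
By Proposition \ref{formal}, $\rho_i$ commutes with base change and is invariant under $\sim$. It is also \emph{unchanged when an unpointed family is added as a disjoint summand}.

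Let $\phi:T\to E$ be a bundle map on $Y$ with $\operatorname{rk}E-\operatorname{rk}T=\kappa$. It defines a section of $E\otimes\cO(1)$ on the bundle of lines $\bP(T\oplus\cO)$. Let $B(\phi)$ be the zero locus, pointed by the origin of $T$. This is a pointed family with $C_\sigma=C(\phi)$. Write $\rho_i(\phi)$ for its series. For a bundle $K$, the equations given by $id_K$ cut out $\bP(T\oplus\cO)$ regularly in $\bP(T\oplus K\oplus\cO)$. So $B(\phi\oplus id_K)\simeq B(\phi)$, and
\begin{equation}\label{stab}
\rho_i(\phi\oplus id_K)=\rho_i(\phi).
\end{equation}

\begin{prop}\label{linear}
For every pointed family $(X,\sigma)$ and every presentation $\phi$ of $\sigma^*\bT_{X/Y}$, we have $\rho_i(X,\sigma)=\rho_i(\phi)$.
\end{prop}

\begin{proof}
By (I1) we may assume that $Y$ is affine. Choose $T,E,W,g$ as in Lemma \ref{chart}(1). By Lemma \ref{chart}(2) and \eqref{stab}, we may assume that $\phi$ is the linear part of $g$.

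Let $\widetilde W$ be the blow-up of $W\times\bA^1_\tau$ along the zero section of $W\times\{0\}$. It is smooth over $Y$. Its exceptional divisor $\bP(T\oplus\cO)$ is the zero locus of a section $a$ of a line bundle $L$. Both $\tau$ and $g$ vanish on the centre, so
$$\tau=ab,\qquad g=a\tilde g,$$
for sections $b$ of $L^{-1}$ and $\tilde g$ of $E\otimes L^{-1}$.

The morphism $Z(\tilde g)\to Z(g)\times\bA^1$ is projective, and it is an isomorphism outside $\sigma(Y)\times\{0\}$. Glue $Z(\tilde g)$ to the complement of $\sigma(Y)\times\{0\}$ in $X\times\bA^1$, and call the result $M$. As $a$ trivializes $L$ on the overlap, $L$, $a$ and $b$ extend to $M$. The morphism $M\to X\times\bA^1$ is projective, with $L^{-1}$ relatively ample.

The derived scheme $M$ is quasi-smooth of codimension $\kappa-1$ over $Y$, hence of codimension $\kappa$ over $Y\times\bA^1$. Its critical locus over $Y\times\bA^1$ lies above $(C(X/Y)\cup\sigma(Y))\times\bA^1$, so it is proper. Thus $M$ is a homotopy from $M_0=Z(ab)$ to $M_1=X$.

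Let $x$ be the fibre coordinate on $T$, and consider the chart $x=\tau x'$ of $\widetilde W$. There $a=\tau$ and $b=1$, and
$$\tilde g=\phi(x')+(\text{terms of order}\ge2\text{ in }x').$$
So $x'=0$ is a section of $M$ over $Y\times\bA^1$ which extends $\sigma$ and misses $Z(b)$. It meets the critical locus exactly over $C(\phi)\times\bA^1$. Let $\sigma_0$ be its value at $\tau=0$.

On the exceptional divisor, $\tilde g$ is the section defined by $\phi$. In the notation of Proposition \ref{dpr}, this says that $(B,\sigma_0)=B(\phi)$. That proposition now gives
$$\rho_i(X,\sigma)=\rho_i(M_0,\sigma_0)=\rho_i(M_0\sqcup P,\sigma_0)=\rho_i(A\sqcup B,\sigma_0)=\rho_i(\phi).\qedhere$$
\end{proof}

\subsection{Source multi-singularity loci classes}

\begin{lem}\label{poly}
There are critical polynomials $\bar R_{i,\alpha}$, homogeneous of degree $\ell(\alpha+e_i)-\kappa$, such that $\rho_i(\phi)=\sum_\alpha\bar R_{i,\alpha}(\phi)\,t^\alpha$ for every $\phi$.
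\end{lem}

\begin{proof}
Consider the coefficient of $t^\alpha$. It has degree $d=\ell(\alpha+e_i)-\kappa$. Fix $m=\operatorname{rk}T$. The stack $[\Hom_m/G]$ is approximated by the total spaces of the bundles $\Hom(T,E)$ over products of two Grassmannians. These are smooth, and every bundle map on an affine scheme is pulled back from one of them. By base change and (I1), the coefficient is therefore the pull-back of a single element of $\CH^G_*(\Sigma)$. The image of this element in $\CH_G^*(\Hom_m)$ is an integer polynomial $P_m(c(T),c(E))$.

For $m+\kappa\ge d$, put $\bar R_{i,\alpha}(c)=P_m(1,c)$. By \eqref{stab} with $K$ trivial, this does not depend on $m$.

Now let $m$ be arbitrary and let $Y$ be affine. Choose $K$ such that $T\oplus K$ is trivial of large rank. Then \eqref{stab} gives
$$P_m(c(T),c(E))=\bar R_{i,\alpha}(c(E\oplus K))=\bar R_{i,\alpha}(c(E-T))\qquad\text{in }\CH^*(Y).$$
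Taking for $Y$ a Jouanolou torsor over a large approximation shows that this is an identity of polynomials. So $\bar R_{i,\alpha}$ is critical, and by Lemma \ref{inj} our element of $\CH_*^G(\Sigma)$ is its unique lift.
\end{proof}

\begin{proof}[Proof of Theorem \ref{source}]
Consider the family $X\times_YX\to X$ with its diagonal section. Its tangent complex restricts on the diagonal to $\bT_{X/Y}$. Its series $\bar m_i$ is $\bar m_i(f)$ by definition, and its series $\bar n$ is $f^*\bar n(f)$ by base change. Proposition \ref{linear} and Lemma \ref{poly} give
$$\bar m_i(f)\cdot f^*\bar n(f)^{-1}=\sum_\beta\bar R_{i,\beta}(\phi)\,t^\beta$$
for every presentation $\phi$. This is \eqref{herbert}, and it shows that $\bar R_{i,\beta}(\phi)$ does not depend on $\phi$. Applying $f_*$ and Proposition \ref{formal}(3) gives \eqref{newton}.

By induction on $\alpha$, \eqref{newton} determines $f_*\bar R_{i,\alpha}(f)$ for all $f$. Uniqueness then follows from Lemma \ref{detect}.
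\end{proof}

\begin{proof}[Proof of Corollary \ref{ordered}]
Put $\bar R_i=\sum\bar R_{i,\alpha}t^\alpha$ and $\partial_i=\partial/\partial t_i$. For a proper map of smooth varieties, \eqref{newton} reads
\begin{equation}\label{dlog}
f_*\bar R_i(f)=\partial_i\bar n(f)/\bar n(f).
\end{equation}
Hence $f_*(\partial_j\bar R_i-\partial_i\bar R_j)(f)=0$, and Lemma \ref{detect} gives $\partial_j\bar R_i=\partial_i\bar R_j$. For $i\ne j$, the coefficient of $t^{\alpha-e_i-e_j}$ yields
$$\alpha_j\bar R_{i,\alpha-e_i}=\alpha_i\bar R_{j,\alpha-e_j}.$$
Multiplying by $\alpha!/(\alpha_i\alpha_j)$ shows that $R_\alpha$ is independent of $i$. It is divisible by each $\alpha!/\alpha_i$ with $\alpha_i>0$, and the least common multiple of these numbers is $\alpha!/\gcd(\alpha_1,\dots,\alpha_\nu)$.

Let $\eta_1=\theta_i$, and let $(\eta_2,\dots,\eta_r)$ have content $\alpha$. It has $\alpha!/(\beta!\gamma!)$ subtuples of content $\beta$. So multiplying \eqref{herbert} and \eqref{newton} by $\alpha!$ gives
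$$m_{\ue}=\sum_{J\ni1}R_J\cdot f^*n_{J^c},\qquad n_{\ue}=\sum_{J\ni1}f_*(R_J)\cdot n_{J^c},$$
where $J$ runs over subsets of $\{1,\dots,r\}$ and $n_\emptyset=1$. Induction on $r$ gives \eqref{kaz}.
\end{proof}

\begin{rem}[A check]
The proof expresses $\bar R_i$ as a quotient of two series of tautological integrals on Hilbert schemes of $\bP(T\oplus\cO)$. Take the type $A_0$ and $\phi=0$. Let $T$ be a line bundle with $c_1(T)=x$, let $y_a$ be the Chern roots of $E$, and put $p_j=\prod_a(y_a-jx)$. In the torus localization formula, the contributions of the point at infinity cancel in the quotient. What is left is
$$\bar R(t)=\Big(\sum_{r\ge0}\frac{p_1\cdots p_r}{r!\,x^r}\,t^r\Big)\Big/\Big(\sum_{r\ge0}\frac{p_0\cdots p_{r-1}}{r!\,x^r}\,t^r\Big).$$
For $\kappa=1$ we have $c_1=(p_0-p_1)/x$ and $c_2=p_1$. The series begins $1-c_1t+(c_1^2+c_2)t^2$, in agreement with Table \ref{tab}.
\end{rem}

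\subsection{Target multi-singularity loci classes}\label{prooftarget}

\begin{proof}[Proof of Theorem \ref{target}]
By Proposition \ref{formal}(2), $\bar n$ takes disjoint unions to products in the group of series with constant term $1$. Consider a relation ($\Omega$1). The part of $M$ over $\bA^1$ is a homotopy from $M_0$ to $M_1$. On it, the coordinate of $\bA^1$ factors as $ab$, where $a$ is the canonical section of $L=\cO(B)$. We have $L|_D=N_{D/A}$. Proposition \ref{dpr} gives
$$\bar n(M_1)\,\bar n(P)=\bar n(A)\,\bar n(B).$$
So $\bar n$ defines a homomorphism on $\Omega^\kappa(Y)$. This proves (1). Statement (2) is Corollary \ref{splitO}.

This homomorphism commutes with all pull-backs between smooth varieties. Indeed, a transverse fibre product agrees with the derived one. So Proposition \ref{formal}(1) gives the claim for smooth morphisms, and together with ($\Omega$2) it gives the claim for closed embeddings. Every morphism is the composite of its graph and a smooth projection.

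Let $\Pi=(\bP^N)^p$ with $N$ large. Let $\xi_j\in\Omega^1(\Pi)$ and $x_j\in\CH^1(\Pi)$ be the hyperplane classes. The class $[V]\xi^d$ is represented by the map $g:V\times\Lambda\to\Pi$, where $\Lambda$ is a product of linear subspaces of codimensions $d_j$. We have $g_*R(g)=s_R([V]\xi^d)$. Integrating \eqref{dlog} gives
$$\bar n(g)=\exp\Big(\sum_{\alpha\ne0}g_*R_\alpha(g)\,\frac{t^\alpha}{\alpha!}\Big)\qquad\text{in }\CH^*(\Pi)_\Q[[t]].$$
Both $\bar n$ and $\Phi$ take sums to products. Hence, for every $F$ of degree $\kappa$,
\begin{equation}\label{model}
\bar n(F(\xi))=\Phi_F(x)\qquad\text{in }\CH^*(\Pi)_\Q[[t]].
\end{equation}
The left side has coefficients in $\CH^*(\Pi)=\Z[x]/(x_1^{N+1},\dots,x_p^{N+1})$. Letting $N$ grow shows that $\Phi_F$ has integer coefficients. As $\CH^*(\Pi)$ is torsion-free, \eqref{model} then holds integrally.

Take data as in (2). On a Jouanolou torsor over $Y'$ the $L_j$ are globally generated, so they are pulled back from the hyperplane bundles by a map to some $\Pi$. Pulling back \eqref{model} and using (I1), we get
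$$\pi^*\bar n(f)=\bar n(\pi^*[f])=\Phi_F\big(c_1(L_1),\dots,c_1(L_p)\big).$$
Since $\pi_*\pi^*$ is the identity on $\CH^*(Y)$, this proves (3).
\end{proof}

\section{Perspectives}

Theorem \ref{source} has no restriction on the field, the codimension or the singularities. Theorem \ref{target} is proved only for proper maps of smooth varieties in characteristic zero. The characteristic enters only through \S5, that is, through Hironaka's theorems and ($\Omega$1)--($\Omega$3). Over any field, $\bar n$ satisfies the double-point relation by Proposition \ref{dpr}, and \eqref{newton} determines $\gcd(\alpha_1,\dots,\alpha_\nu)\,\bar n_\alpha$ from the lower classes. We have not proved a formula for $\bar n_\alpha$ itself, for general $\alpha$, in positive characteristic or for maps which are proper only on their critical locus.

We have also not treated Kazarian's formulas for Legendre maps \cite{Kaz03}. The method would need a version of Lemma \ref{moves} which respects the contact structure.

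\end{document}
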